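\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{The action dimension of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\I{{\mathcal I}}
\def\T{{\mathcal T}}
\def\M{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cA{{\mathcal A}}
\def\G{{\Gamma}}
\def\Om{{\Omega}}
\newcommand{\spn}[1]{\langle #1\rangle}
\def\actdim{\operatorname{actdim}}
\def\cd{\operatorname{cd}}
\def\Mod{\operatorname{Mod}}

\begin{document}
\maketitle

\begin{abstract}
We show that the Torelli group of a closed surface of genus $g\ge2$ acts properly discontinuously on a contractible manifold of dimension $4g-6$, and on none of smaller dimension. We also settle a problem of Hain by proving that the Torelli space of curves of compact type has CW-dimension $\lfloor 7g/3\rfloor-4$.
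\end{abstract}

\section{Introduction}

In \cite{BKK} Bestvina, Kapovich and Kleiner defined the {\it action dimension} $\actdim G$ of a discrete group, the least dimension of a contractible manifold on which $G$ acts properly discontinuously. For lattices in semisimple Lie groups \cite{BF} and for mapping class groups \cite{Des} the classical actions turned out to be optimal. Thus the mapping class group $\Mod(S)$ of a closed oriented surface $S$ of genus $g\ge2$ has action dimension $6g-6$, the dimension of Teichm\"uller space.

The {\it Torelli group} $\I_g$ is the kernel of the action of $\Mod(S)$ on $H_1(S;\Z)$. It acts freely on Teichm\"uller space, and the quotient is {\it Torelli space} $\T_g$. Bestvina, Bux and Margalit \cite{BBM} proved that $\I_g$ has cohomological dimension $3g-5$. This gives
$$3g-5\le\actdim\I_g\le 6g-10,$$
the second inequality by thickening a classifying space. We know of no earlier determination of $\actdim\I_g$ for any $g\ge3$. Our main result computes it in every genus.

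\begin{thm}\label{main}
For $g\ge2$ we have $\actdim\I_g=4g-6$. More precisely, $\T_g$ is homotopy equivalent to a smooth manifold of dimension $4g-6$, and $\I_g$ has no properly discontinuous action on a contractible topological manifold of smaller dimension.
\end{thm}

\noindent For instance, the 12-manifold $\T_3$ has the homotopy type of a 6-manifold, although it does not have the homotopy type of a 3-complex.

Our second result concerns the partial compactification $\T_g^c$ of $\T_g$ by stable curves of compact type. In \cite[\S4]{Hain} Hain posed the problem of finding good bounds for its {\it CW-dimension}, the least dimension of a homotopy equivalent complex. He showed that this number lies between $2g-4$ and $\lfloor 7g/2\rfloor-4$, and singled out $g=3$ as the first case to be determined.

\begin{thm}\label{ct}
For $g\ge2$ the CW-dimension of $\T_g^c$ is $\lfloor 7g/3\rfloor-4$.
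\end{thm}

The upper bounds in both theorems come from one estimate. Let $\hat\T_g$ be the real oriented blow-up of $\T_g^c$ along the divisor of singular curves. It is a manifold with corners whose interior is $\T_g$.

\begin{thm}\label{rel}
For $g\ge2$ and every local system $L$ on $\hat\T_g$,
$$H^k(\hat\T_g,\partial\hat\T_g;L)=0\quad\text{for all }k>2g-3.$$
\end{thm}

Theorem \ref{rel} is proved in Section \ref{sec:multi}. Since $2g-3$ is half of $4g-6$, it allows us to build the manifold in Theorem \ref{main} by induction on the genus: the boundary is assembled from manifolds of lower genus, and the remaining handles can be attached by general position. The lower bound is a Borsuk--Ulam argument, a form of the obstruction in \cite{BKK}. Both steps are in Section \ref{sec:main}. Theorem \ref{ct} is proved in Section \ref{sec:ct}.

\section{Torelli spaces and dimensions of pairs}

\subsection{The boundary}

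We recall some standard facts; see \cite[\S2]{Hain} and \cite{ACG}. Let $V$ be a unimodular symplectic lattice of rank $2h$. Denote by $\T^c_{V,n}$ the complex manifold of stable $n$-pointed curves of compact type whose first homology is identified with $V$. We omit $n$ when it is 0, and write $h$ for $V$ when only the rank matters. Thus $\T^c_{0,n}=\overline\M_{0,n}$. For $h=1$ we set $\T_V^c=\T^c_{V,1}$, the upper half plane.

The singular curves form a locally finite normal crossing divisor $D\subset\T_V^c$, with complement $\T_V$. The strata are indexed by stable trees whose vertices are labelled by the summands of an orthogonal decomposition of $V$. Different edges of such a tree give different splittings of $V$. The closure of a stratum is $\prod_v\T^c_{h_v,n_v}$, where $h_v$ and $n_v$ are the genus and valence of the vertex $v$. In particular, the irreducible components of $D$ are the manifolds
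$$D(V_1,V_2)=\T^c_{V_1,1}\times\T^c_{V_2,1},\qquad V=V_1\oplus V_2,\quad V_i\ne0.$$
Forgetting the marked points defines a proper map $p:D(V_1,V_2)\to\T^c_{V_1}\times\T^c_{V_2}$. On each stratum $p$ is a fiber bundle over a stratum.

If $\hat X$ is the real oriented blow-up of a complex manifold $X$ along a normal crossing divisor, and $j$ is the inclusion of the complement of the divisor, then
\begin{equation}\label{shriek}
H^*(\hat X,\partial\hat X;L)=H^*(X;j_!L).
\end{equation}

A {\it multicurve} is a possibly empty set of disjoint isotopy classes of essential simple closed curves. Let $\cP$ be the poset of multicurves on $S$, and let $\cS\subset\cP$ consist of those containing a separating curve. We identify posets with their realizations, and write $P_G=EG\times_GP$ for the Borel construction.

The orbifold universal cover of the real blow-up of the Deligne--Mumford space is Harvey's bordification of Teichm\"uller space (\cite{Harvey}, \cite[Ch.~XV]{ACG}). Its faces are contractible and are indexed by multicurves. Keeping only the faces of multicurves with all components separating, we get the universal cover of $\hat\T_g$. Now $\cP$ is a cone, and $\cS$ retracts to the complex of separating curves. Hence
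\begin{equation}\label{borel}
(\hat\T_g,\partial\hat\T_g)\simeq(\cP_{\I_g},\cS_{\I_g}).
\end{equation}

In genus 2, $\T_2^c$ is the Siegel half space, and the components of $D$ are disjoint and contractible. Mess \cite{Mess2} proved that $\I_2$ is free on a set of separating twists, one for each component. So, up to homotopy, $\hat\T_2$ is obtained from its boundary by attaching 1-cells.

\subsection{Cohomological dimension}

For a CW pair we write $\cd(X,A)\le n$ if $H^k(X,A;L)=0$ for all $k>n$ and all local systems $L$ of abelian groups on $X$. This number does not increase on passing to a covering space. It is subadditive for products of pairs and for fibrations. If $A\subset Y\subset X$, it is at most the larger of $\cd(X,Y)$ and $\cd(Y,A)$. The next lemma is the relative form of a theorem of Wall \cite{Wall1}.

\begin{lemma}\label{wall}
Let $(X,A)$ be a countable CW pair with $X$ connected and $\cd(X,A)\le n$, where $n\ge3$. Then, up to homotopy rel $A$, the space $X$ is obtained from $A$ by attaching countably many cells of dimension $\le n$.
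\end{lemma}

\begin{proof}
Attach cells of dimension $<n$ to $A$ to get an $(n-1)$-connected map $Y\to X$. Then $\cd(X,Y)\le n$, so the relative chain complex of the universal covers is equivalent to a projective module in degree $n$. Wedging countably many $(n-1)$-spheres to $Y$ makes this module free. Attach $n$-cells along a basis.
\end{proof}

\begin{lemma}[The Covering Lemma]\label{cover}
Let $(X,A)$ be a CW pair and $Q$ a poset of finite height. Suppose $X$ is covered by subcomplexes $X_q$, $q\in Q$, with $X_{q'}\subset X_q$ for $q\le q'$. Assume that for each cell $e$ the set $\{q\mid e\subset X_q\}$ has a greatest element, and that for all $q$
$$\cd(X_q,X_q\cap A)+\cd(Q_{\le q},Q_{<q})\le n.$$
Then $\cd(X,A)\le n$. Moreover, if $q$ is minimal, the restriction $H^n(X,A;L)\to H^n(X_q,X_q\cap A;L)$ is onto.
\end{lemma}

\begin{proof}
Let $Y=\bigcup_q Q_{\le q}\times X_q$, and let $Y_A$ be the part lying over $A$. Over each open cell of $X$ the fiber of $Y\to X$ is a cone, so $(Y,Y_A)\simeq(X,A)$. Build $Y$ from $Y_A$ by adding the elements $q$ in order of height. Each one attaches the product pair $(Q_{\le q},Q_{<q})\times(X_q,X_q\cap A)$, which has $\cd\le n$. This proves the first statement. For the second, add the given minimal element before all the others.
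\end{proof}

\section{Multicurves}\label{sec:multi}

Throughout this section $G=\I_g$.

\begin{definition}
The {\it type} $\Om(\G)$ of a multicurve $\G$ is the set of nonzero classes in $H_1(S;\Q)$, taken up to sign, that are represented by curves of $\G$. For a type $\Om$ we denote its span by $\spn\Om$ and put
$$\nu(\Om)=|\Om|-\dim\spn\Om.$$
\end{definition}

A simple cycle in the dual graph of $\G$ lifts to a loop in $S$. Intersection with this loop is a homomorphism $\lambda:H_1(S;\Z)\to\Z$ that is $\pm1$ on the curves dual to edges of the cycle and 0 on the other curves of $\G$. We use these homomorphisms to construct symmetric forms. The second statement below is due to Vautaw \cite{Vautaw}.

\begin{lemma}\label{squares}
For each $c\in\Om(\G)$ there is an integral symmetric bilinear form $q$ on $H_1(S;\Z)$ with $q(c,c)>0$ and $q(c',c')=0$ for all other $c'\in\Om(\G)$. The multitwists about $\G$ that lie in $G$ form a free abelian group of rank $|\G|-|\Om(\G)|$.
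\end{lemma}

\begin{proof}
Keep one curve for each element of $\Om(\G)$ and discard the rest. The resulting dual graph cannot be disconnected by removing one or two edges. By Menger's theorem there are simple cycles $\lambda,\mu$ whose only common edge is $c$; if $c$ is a loop, take $\lambda=\mu$. Put $q=\pm(\lambda\otimes\mu+\mu\otimes\lambda)$.

It follows that the tensors $c\otimes c$, $c\in\Om(\G)$, are linearly independent. A multitwist $\prod T_a^{k_a}$ acts trivially on homology exactly when $\sum k_a[a]\otimes[a]=0$, which gives the rank.
\end{proof}

\subsection{Two lemmas}

The first lemma is a variant of the contractibility of the complex of cycles \cite{BBM}, \cite{Hatcher}. The use of level sets in families of functions goes back to \cite{HT}.

\begin{lemma}[The Spanning Lemma]\label{span}
Let $\Delta$ be a multicurve, and let $x\in H_1(S;\Z)$ have intersection number zero with every curve of $\Delta$. Then the poset $P=\{\G\supset\Delta\mid x\in\spn{\Om(\G)}\}$ is contractible.
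\end{lemma}

\begin{proof}
The class $x$ is represented by an embedded 1-manifold disjoint from $\Delta$, so $P\neq\emptyset$. We show that the inclusion of any finite subposet $K\subset P$ is null-homotopic.

Realize the curves occurring in $K$ by hyperbolic geodesics. For each such curve $c$ choose a closed 1-form $\theta_c$ Poincar\'e dual to $c$, supported in a thin annulus that runs alongside $c$, and pulled back from the interval factor of that annulus. We may assume that all annuli miss $\Delta$, and that disjoint curves have disjoint annuli. For $\G\in K$ write $x=\sum_{c\in\G}w_c[c]$ and set $\theta_\G=\sum w_c\theta_c$.

Let $\Sigma$ be the full simplex with vertex set $K$. It contains the realization of $K$. Linear interpolation assigns to $y\in\Sigma$ a closed form dual to the integral class $x$. Integrating from a base point gives a smooth family of maps $f_y:S\to\R/\Z$. A regular level set of $f_y$ represents $\pm x$. It misses $\Delta$, since $\Delta$ consists of critical points.

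Subdivide $\Sigma$ so finely that for each vertex $v$ some value $t_v$ is regular for all $f_y$ with $y$ in the closed star of $v$. The isotopy classes of the essential components of $f_y^{-1}(t_v)$ do not depend on such $y$. Together with $\Delta$ they form a multicurve $\G_v\in P$. Level sets of one function are disjoint or equal, so
$$\Phi(\sigma)=\bigcup_{v\in\sigma}\G_v$$
is an order-preserving map from the face poset of the subdivision to $P$.

For $\sigma$ in the realization of $K$, let $\Psi(\sigma)$ be the largest element of the chain that carries $\sigma$. Then $\Psi$ is order-preserving and is homotopic to the inclusion of $K$. For $y\in\sigma$ the regular level sets of $f_y$ are parallel to curves of $\Psi(\sigma)$, so $\Phi(\sigma)\subset\Psi(\sigma)$. Hence $\Psi$ is homotopic to a restriction of $\Phi$, which is null-homotopic.
\end{proof}

Now let $\G$ be a multicurve without separating curves. Let $R$ be a component of $S$ cut along $\G$, and assume that $R$ is a sphere with $n$ holes. Call a curve in $R$ {\it allowed} if its homology class is zero or belongs to $\Om(\G)$. Let $\cA(R)$ be the poset of multicurves in $R$ made of allowed nonperipheral curves, and let $\cA'(R)=\cA(R)\setminus\{\emptyset\}$. The pure mapping class group $\Pi=\pi_1(\M_{0,n})$ acts on both.

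\begin{lemma}[The Planar Lemma]\label{planar}
$\cd(\cA(R)_\Pi,\cA'(R)_\Pi)\le n-3$.
\end{lemma}

\begin{proof}
We may assume $n\ge4$. Let $b_1,\dots,b_n\in H_1(S;\Z)$ be the classes of the oriented boundary circles of $R$. For $I\subset\{1,\dots,n\}$ put $b_I=\sum_{i\in I}b_i$. The boundary divisor $D_I\subset\overline\M_{0,n}$ corresponds to curves of class $\pm b_I$. Let $U$ be obtained from $\overline\M_{0,n}$ by deleting the divisors whose curves are not allowed, and let $j:\M_{0,n}\to U$ be the inclusion. As in (\ref{shriek}) and (\ref{borel}), we have to show that $H^k(U;j_!L)=0$ for $k>n-3$.

Consider the lattice of integral symmetric forms $q$ on $H_1(S;\Z)$ such that $q(c,c)=0$ for all $c\in\Om(\G)$. For such a form set
\begin{equation}\label{unit}
u_q=\prod_{i\ne k}(z_i-z_k)^{q(b_i,b_k)}.
\end{equation}
Since $\sum_{k\ne i}q(b_i,b_k)=-q(b_i,b_i)=0$, this expression is M\"obius invariant. It defines a unit on $\M_{0,n}$ whose order along $D_I$ is $q(b_I,b_I)$. So $u_q$ is a unit on $U$, and a basis of the lattice gives a morphism $u:U\to(\C^*)^N$.

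{\bf Claim 1.} $u$ is proper.

The divisors through a point of $\overline\M_{0,n}\setminus U$ correspond to disjoint curves in $R$, not all allowed. Apply Lemma \ref{squares} to the union of these curves with $\G$. We get a form $q$ in our lattice that is positive on each of them that is not allowed. Then $u_q$ tends to 0 at the given point.

{\bf Claim 2.} The restriction of $u$ to $\M_{0,n}$ has finite fibers.

This is a weak Torelli theorem for stable curves (compare \cite{CV}), and we check it directly. Divide $\{1,\dots,n\}$ into {\it blocks} according to the components of the complement of the vertex $R$ in the dual graph of $\G$. No edge separates, so each block has at least two elements.

Suppose $\lambda$ and $\mu$ are edge-disjoint simple cycles that pass through $R$ along the half-edges $i,i'$ and $k,k'$ respectively. Then $q=\lambda\otimes\mu+\mu\otimes\lambda$ is in our lattice, and $u_q$ is, up to sign, the square of a cross-ratio of $z_i,z_{i'},z_k,z_{k'}$. Such cycles exist for any two pairs taken from two different blocks. They also exist for some pairing of any four elements of one block, since four leaves of a tree can be paired by edge-disjoint paths. On a connected component of a fiber of $u|\M_{0,n}$ all these cross-ratios are therefore constant. We deduce that the configuration is constant.

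If some block has at least three elements, normalize three of its points. Its other points are then constant. For $k,k'$ in another block, the values of $(z-z_k)/(z-z_{k'})$ at the three points have constant ratios. This determines that M\"obius map up to a scalar, and so determines $z_k$ and $z_{k'}$.

If all blocks are pairs, normalize the first two to $(0,\infty)$ and $(1,\alpha)$. Then $\alpha\ne1$ is constant, and any further pair is $(z,\beta z)$ with $\beta\ne1$ constant. The cross-ratio
$$\frac{(z-1)(\beta z-\alpha)}{(z-\alpha)(\beta z-1)}$$
is a nonconstant function of $z$, so $z$ is constant too. This proves Claim 2.

Let $U\overset\pi\to Z\to(\C^*)^N$ be the Stein factorization of $u$. Then $Z$ is an affine variety of dimension $n-3$. By Claim 2 and Zariski's main theorem, $\pi j$ is an open embedding. As $\pi$ is proper, $H^k(U;j_!L)=H^k(Z;(\pi j)_!L)$.

Artin's vanishing theorem says that if a sheaf on an affine variety $Z$ is locally constant on the strata of an algebraic stratification, then its cohomology vanishes above degree $\dim Z$. No finiteness of the stalks is required \cite[Theorem 3.59]{MS}. The lemma follows.
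\end{proof}

\subsection{The induction}

For a type $\Om$ let
$$\cP(\Om)=\{\G\mid\Om(\G)\supset\Om\},\qquad \cP^=(\Om)=\{\G\mid\Om(\G)=\Om\}.$$
For a $G$-invariant subposet $P\subset\cP$ we denote by $[P]$ the pair $(P_G,(P\cap\cS)_G)$. By (\ref{borel}), Theorem \ref{rel} is the case $\Om=\emptyset$ of the following statement.

\begin{prop}\label{types}
$\cd[\cP(\Om)]\le 2g-3-\nu(\Om)$ for every type $\Om$.
\end{prop}

\begin{proof}
Let $r:\cP(\Om)\to\cP^=(\Om)$ delete the nonseparating curves whose classes are not in $\Om$. It is an equivariant order-preserving retraction with $r(\G)\subset\G$, and it preserves $\cS$. Hence $[\cP(\Om)]\simeq[\cP^=(\Om)]$. The subspace $\spn\Om$ is isotropic, and we use downward induction on its dimension.

Suppose first that $\dim\spn\Om=g$. Starting from $\cP^=(\Om)\cap\cS$, add the remaining multicurves of $\cP^=(\Om)$ in order of decreasing cardinality. The orbit of $\G$, with stabilizer $G_\G$, attaches the pair
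\begin{equation}\label{piece}
\big((\cP^=(\Om)_{\ge\G})_{G_\G},\ (\cP^=(\Om)_{>\G})_{G_\G}\big).
\end{equation}
All components $R$ of $S$ cut along $\G$ are planar, and the pair of posets in (\ref{piece}) is the product of the pairs $(\cA(R),\cA'(R))$.

The group $G_\G$ preserves each curve of $\G$ and each of its sides \cite[Theorem 1.2]{Ivanov}. So it maps to the product of the pure mapping class groups of the components. The kernel consists of multitwists, and acts trivially on the posets. Let $n_R$ be the number of holes of $R$. By Lemma \ref{squares} and the Planar Lemma, (\ref{piece}) has $\cd$ at most
$$|\G|-|\Om|+\sum_R(n_R-3)=3g-3-|\Om|=2g-3-\nu(\Om).$$

Now suppose that $\dim\spn\Om<g$. Choose an integral class $x\in\spn\Om^\perp\setminus\spn\Om$ and put
$$P=\{\G\in\cP(\Om)\mid x\in\spn{\Om(\G)}\}.$$
For $\Delta\in\cP^=(\Om)$ the poset $\{\G\in P\mid r(\G)\supset\Delta\}$ is contractible by the Spanning Lemma, and it lies in $\cS$ if $\Delta$ does. By Quillen's fiber lemma \cite[Proposition 1.6]{Quillen}, $r$ gives an equivalence $[P]\to[\cP^=(\Om)]$. So the inclusion $[P]\to[\cP(\Om)]$ is an equivalence.

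Let $Q$ be the poset of types $\Om'\supset\Om$ with $x\in\spn{\Om'}$. We apply the Covering Lemma to the cover of $P_G$ by the spaces $\cP(\Om')_G$, $\Om'\in Q$. For a cell lying over a chain $\G_0\subset\dots\subset\G_k$ the greatest index is $\Om(\G_0)$. By induction $\cd[\cP(\Om')]\le2g-3-\nu(\Om')$. It remains to see that
$$\cd(Q_{\le\Om'},Q_{<\Om'})\le\nu(\Om')-\nu(\Om).$$
Choose signs for the elements of $E=\Om'\setminus\Om$ and let
$$A=\Big\{w\in\R^E\ \Big|\ \sum w_ee\equiv x \bmod \spn\Om\otimes\R\Big\},\qquad A_e=\{w\in A\mid w_e=0\}.$$
Then $A$ is an affine space of dimension $\nu(\Om')-\nu(\Om)$. For nonempty $F\subset E$ we have $\Om'\setminus F\in Q$ exactly when $\bigcap_{e\in F}A_e\ne\emptyset$. By the nerve theorem, $(Q_{\le\Om'},Q_{<\Om'})\simeq(A,\bigcup A_e)$, and the inequality follows.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{The upper bound}

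Let $V\subset H_1(S;\Z)$ be a unimodular summand of rank $2h>0$. Put $E_V=\T_V^c\times(V\otimes\R^2)$, stratified by the first factor. The second factor only serves to make room for embeddings. We keep the notation $D$ and $D(V_1,V_2)$ for the corresponding subsets of $E_V$, so that $p$ now maps $D(V_1,V_2)$ to $E_{V_1}\times E_{V_2}$.

\begin{prop}\label{model}
For every $V$ one can choose a properly embedded smooth submanifold $M_V\subset E_V$, and a smooth map $s_V$ from a neighborhood of $M_V$ to $V\otimes\R^3$ with zero set $M_V$, such that:
\begin{enumerate}
\item The restriction of $s_V$ to each stratum is a submersion.
\item For each stratum $Z$ the inclusion $M_V\cap Z\to Z$ is a homotopy equivalence.
\item $M_V\cap D(V_1,V_2)=p^{-1}(M_{V_1}\times M_{V_2})$, and near this set the restriction of $s_V$ to $D(V_1,V_2)$ is $(s_{V_1}\oplus s_{V_2})\circ p$.
\end{enumerate}
\end{prop}

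\begin{proof}
If $h=1$ then $E_V\cong\R^6$. Take a point for $M_V$ and a chart for $s_V$. Now let $h\ge2$, and assume that the choices have been made for all summands of smaller rank. Put $n=2h-3$. The manifold $M_V$ will have dimension $(6h-6)+4h-6h=2n$. Let $B\subset D$ be the union of the sets prescribed in item 3. It is closed in $E_V$.

{\bf Claim 1.} There is a smooth map $s$, defined near $B$, that satisfies items 1 and 3.

A nonempty intersection of two components of $D$ is the closed stratum of a chain with three vertices, labelled by nonzero summands $U_1,U_2,U_3$. By item 3 for $U_1\oplus U_2$ and for $U_2\oplus U_3$, both components prescribe there the preimage of $\prod M_{U_i}$ and the pullback of $\bigoplus s_{U_i}$. So the prescriptions agree, and define $s$ on a neighborhood of $B$ in $D$.

In coordinates in which $D=\{t_1\cdots t_k=0\}$, let $\mathrm{pr}_I$ set the $t_i$ with $i\in I$ equal to zero. Then
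$$\sum_{I\ne\emptyset}(-1)^{|I|+1}s\circ\mathrm{pr}_I$$
is a smooth local extension of $s$. Patch these extensions by a partition of unity. Since $p$ maps strata submersively to strata, item 1 holds along $B$, and hence near $B$.

Thus $M'=s^{-1}(0)$ is a $2n$-manifold transverse to all strata, with $M'\cap D=B$. Its preimage $\hat M'$ in the real blow-up $\hat E_V$ is a manifold with corners, whose boundary $\hat B$ is the preimage of $B$.

{\bf Claim 2.} The inclusion $\hat B\to\partial\hat E_V$ is a homotopy equivalence.

On a stratum $Z\subset D$ the map $p$ is a fiber bundle over a stratum. So $B\cap Z\to Z$ is an equivalence by induction. The open faces of $\partial\hat E_V$ are torus bundles over these strata, and each closed face of a manifold with corners has the homotopy type of its interior. The inclusion is therefore an equivalence on every closed face, and so on their union.

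Let $N_0\subset\hat M'$ be a collar of $\hat B$ whose other end $\partial_+N_0$ is a smooth hypersurface, and let $f:N_0\to\hat\T_V$ be the projection. Away from $\hat B$, the differential $ds$ gives a stable isomorphism between $TN_0$ and $f^*T\T_V$.

{\bf Claim 3.} One can enlarge $N_0$ across $\partial_+N_0$ to a $2n$-manifold $N$ with boundary $\hat B$, so that $f$ extends to a homotopy equivalence $N\to\hat\T_V$ taking $N\setminus\hat B$ into $\T_V$, and the stable isomorphism extends as well.

Up to homotopy, $\hat\T_V$ is obtained from $N_0$ by attaching countably many cells of dimension $\le n$. For $h\ge3$ this follows from Claim 2, Theorem \ref{rel} and Lemma \ref{wall}. For $h=2$ use Claim 2 and Mess's theorem. Enumerate the cells so that each is attached to $N_0$ and earlier cells. We replace them one at a time by handles, as in surgery below the middle dimension \cite[\S1]{Wall2}.

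Suppose that $N_i$ has been built and that the next cell has dimension $k\le n$. Seen from its free boundary $\partial_+N_i$, the manifold $N_i$ has only handles of index $\ge n$. So the attaching $(k-1)$-sphere can be homotoped into $\partial_+N_i$. It can be embedded there because $2(k-1)<2n-1$. The cell gives a null-homotopy of its image in $\T_V$, and hence a stable framing of its normal bundle. This bundle has rank $2n-k\ge k$, so the stable framing comes from a framing. Attach a handle with this framing. Then $f$ and the stable isomorphism extend. Add an outer collar and call the result $N_{i+1}$. The union $N=\bigcup N_i$ proves Claim 3.

Collapse $\hat B$ back to $B$. We get a smooth $2n$-manifold $M$ that agrees with $M'$ near $B$, and a map $f:M\to\T_V^c$. Let $K$ be a small neighborhood of $B$ in $M$ that is closed in both $M$ and $E_V$.

The inclusion of $K$ extends to a proper map $(f,\phi):M\to E_V$. To see this, choose proper functions $\lambda\ge1$ on $\T_V^c$ and $\rho\ge0$ on $M$, with $\rho=\lambda f+|\phi|$ on $K$. Extend $\phi$ so that $|\phi|\ge\rho/2$ wherever $\lambda f\le\rho/2$. This is possible because the unit sphere of $V\otimes\R^2$ has dimension $4h-1>\dim M$.

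Since $2\dim M<\dim E_V$, a small perturbation away from $B$ makes this map a proper embedding, with $M\setminus B$ disjoint from $D$. Let $M_V$ be the image. Its normal bundle has rank $6h>\dim M+1$, and has a stable trivialization extending the one given by $ds$ near $B$. So that trivialization extends over $M_V$. A tubular neighborhood now gives a defining map for $M_V$ with the same derivative as $s$ along $M_V$ near $B$. Patching the two gives $s_V$. Items 1 and 3 hold by construction, and item 2 was checked in Claims 2 and 3.
\end{proof}

\subsection{The lower bound}

The following condition plays the role of the expanding maps of \cite{BKK}. It refers to one scale at a time, which is convenient for extensions.

\begin{definition}\label{spread}
A group $G$ is {\it $m$-spread} if there are a contractible free $G$-complex $E$ and a compact set $K\subset E$ with the following property. For every compact $C\subset E$ there is a map $\phi:D^m\to GK$ such that no translate of $C$ contains both $\phi(z)$ and $\phi(-z)$ for any $z\in\partial D^m$.
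\end{definition}

\begin{lemma}\label{obstruct}
This property does not depend on the choice of $E$, and it passes to groups containing $G$. If $G$ is $m$-spread, then $\actdim G\ge m$.
\end{lemma}

\begin{proof}
Let $G\subset G'$. Let $W$ be a contractible free $G'$-complex, or a contractible manifold with a properly discontinuous action of $G'$. Choose a $G$-equivariant map $f:E\to W$ and a compact set $C'\subset W$. Suppose $y\in aK$ and $y'\in a'K$ have images in one $G'$-translate of $C'$. Then $a^{-1}a'$ lies in a finite set $F\subset G$ that does not depend on $y,y'$. So $y$ and $y'$ lie in one translate of $K\cup FK$. Composing with $f$ proves the first two statements.

If $W$ is a $k$-manifold, which we may assume has no boundary, we get a map $S^{m-1}\to W$ that identifies no antipodal points. The space of ordered pairs of distinct points of $W$ is $\Z/2$-equivariantly homotopy equivalent to $S^{k-1}$ \cite[\S2.1]{BKK}. Hence $k\ge m$ by the Borsuk--Ulam theorem.
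\end{proof}

We will use Mess's unit tangent bundle subgroups \cite{Mess1}. As in \cite{BF} and \cite{Des}, each factor is enlarged by a ray to gain one more dimension. The next lemma isolates that device.

\begin{lemma}[The Ray Lemma]\label{ray}
Let $\tilde N$ be $\R$, or the universal cover of the unit tangent bundle of a closed hyperbolic surface, and let $d=\dim\tilde N$. Give $\tilde N\vee[0,\infty)$ the path metric. For every $R$ there is a map $\psi:D^{d+1}\to\tilde N\vee[0,\infty)$ that sends antipodal boundary points more than $R$ apart.
\end{lemma}

\begin{proof}
We first find $\chi:D^d\to\tilde N$, taking 0 to the base point, such that $\chi(rv)$ and $\chi(-v)$ are more than $R$ apart for all $v\in\partial D^d$ and $r\in[0,1]$. For $d=1$ take a long interval. For $d=3$ write the line bundle $\tilde N\to{\mathbb H}^2$ as ${\mathbb H}^2\times\R$. Identify $D^3$ radially with the product of a disk of radius $R+1$, in exponential coordinates, and an interval $[-T,T]$. Either the projections of the two points to ${\mathbb H}^2$ are more than $R$ apart, or their last coordinates differ by at least $T$. So a large $T$ works.

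View $S^d$ as two copies of $D^d$, with $v$ in one copy antipodal to $-v$ in the other. Write $v=r\hat v$ with $|\hat v|=1$. On the lower copy let $\psi=\chi(\hat v)$ for $r\ge1/3$, and $\psi=\chi(3v)$ for $r\le1/3$. On the upper copy let $\psi=\chi((3r-2)\hat v)$ for $r\ge2/3$. As $r$ decreases from $2/3$ to $1/3$, let $\psi$ move along the ray to the point $R+1$, and let it stay there for $r\le1/3$. Antipodal points are more than $R$ apart in each of the three ranges. Extend over $D^{d+1}$ by contractibility.
\end{proof}

Choose essential subsurfaces
$$Y_0\subset\Sigma_1\subset Y_1\subset\dots\subset\Sigma_{g-1}\subset Y_{g-1}\subset S,$$
where $\Sigma_k$ has genus $k$ and one boundary curve $\delta_k$, and $Y_k$ has genus $k$ and two boundary curves, both nonseparating in $S$. Then $Y_k\setminus Y_{k-1}$ is a four-holed sphere containing $\delta_k$. Pick a curve $\epsilon_k\ne\delta_k$ in it that partitions the holes in the same way. This curve separates $S$ and crosses $\delta_k$.

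Let $\bar\Sigma_k$ be $\Sigma_k$ capped with a disk. Let $U_k$ be the kernel of $\Mod(\Sigma_k)\to\Mod(\bar\Sigma_k)$. Then $U_1=\spn{T_{\delta_1}}$, and for $k\ge2$ the group $U_k$ is the fundamental group of the unit tangent bundle of $\bar\Sigma_k$ \cite{FM}. We view $\Mod(\Sigma_k)$ as a subgroup of $\Mod(S)$ and define
$$G_k=\spn{U_1,T_{\epsilon_1},\dots,U_k,T_{\epsilon_k}}\subset\I_g.$$

\begin{prop}\label{lower}
$G_k$ is $(4k-2)$-spread for $1\le k\le g-1$.
\end{prop}

\begin{proof}
The group $G_1$ is free of rank 2. It is 2-spread by the Ray Lemma, applied to an infinite tripod in its Cayley tree. Let $k\ge2$ and $m=4k-6$, and assume that $B=G_{k-1}$ is $m$-spread. Write $U=U_k$ and $t=T_{\epsilon_k}$. The group $B$ is supported in $Y_{k-1}$, so it normalizes $U$ and commutes with $t$. Nontrivial powers of $t$ move $\delta_k$, so they are not in $UB$.

{\bf Claim 1.} $U\cap B=1$.

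The surface $\bar\Sigma_k$ is obtained by joining the boundary curves $a,b$ of $Y_{k-1}$ with an annulus. So an element of $U\cap B$ is a power of $T_aT_b^{-1}$ \cite[Theorem 3.18]{FM}. Consider the Johnson homomorphism $\tau$ from the Torelli group of $\Sigma_k$ to $\Lambda^3H_1(\Sigma_k)$ \cite{Johnson}. It is natural for inclusions and kills separating twists, so $\tau(B)\subset\Lambda^3H_1(\Sigma_{k-1})$. But $\tau(T_aT_b^{-1})=\pm[a]\wedge\omega$, where $\omega$ is the symplectic element of $\Lambda^2H_1(\Sigma_{k-1})$. No nonzero multiple of this lies in $\Lambda^3H_1(\Sigma_{k-1})$, and the claim follows.

Let $E'$ be the Teichm\"uller space of $\bar\Sigma_k$, and let $\pi:E\to E'$ be the Teichm\"uller space of $\bar\Sigma_k$ with a unit tangent vector. The group $UB$ acts freely and properly on $E$, and by Claim 1 so does $B$ on $E'$. The map $E/U\to E'$ is a bundle whose fiber is the unit tangent bundle $N$. The fibers $\tilde N$ of $\pi$ are contractible, so $\pi$ has a $B$-equivariant section $\sigma$. Attach $E'\times[0,\infty)$ to $E$ along $\sigma$. This gives a bundle $\pi:Z\to E'$ with fiber $\tilde N\vee[0,\infty)$.

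Let $X$ be a contractible free $G_k$-complex. Choose a $UB$-equivariant map $E\to X$. Extend its composition with $\sigma$ to a $B\times\spn t$-equivariant map $E'\times\R\to X$, where $t$ translates $\R$ by 1. Together these maps give $f:Z\to X$.

Let $K'\subset E'$ be a compact set as in Definition \ref{spread} for $B$. Let $K\subset E$ be compact, with $UK$ equal to the preimage of $K'$ in $E$. Every point $y\in Z$ over $BK'$ lies in some set $ubK$ or in some set $bt^j(K'\times[0,1])$, where $u\in U$, $b\in B$ and $j\ge0$. Accordingly we give $y$ a label $\gamma=ubt^j$ in which $j=0$ or $u=1$. There is a compact set $K''\subset X$ such that always $f(y)\in\gamma K''$.

Fix a compact set $C\subset X$. Call $y,y'$ {\it close} if $f(y)$ and $f(y')$ lie in one translate of $C$.

{\bf Claim 2.} For close points with labels $ubt^j$ and $u'b't^{j'}$, the elements $(ub)^{-1}u'b'$ and $j'-j$ range over finite sets depending only on $C$.

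Put $\lambda=(ub)^{-1}u'b'\in UB$. The element $t^{-j}\lambda t^{j'}$ ranges over a finite set. If $j,j'>0$ then $\lambda\in B$ commutes with $t$. So in every case this element equals $\lambda t^{j'-j}$ or $t^{j'-j}\lambda$. Either expression determines $\lambda$ and $j'-j$, because $UB\cap\spn t=1$.

In particular, $b^{-1}b'$ ranges over a finite set. So close points project into one translate of some compact set $C'\subset E'$. Choose $\phi:D^m\to BK'$ for $C'$ as in Definition \ref{spread}. Trivialize the pullback of $Z$ by $\phi$ as
$$D^m\times(\tilde N\vee[0,\infty)),$$
$U$-equivariantly on $D^m\times\tilde N$. Over the compact set $\phi(D^m)$ only finitely many $b$ occur in labels. Hence a point with label $ub$ has fiber coordinate within bounded distance of the $u$-translate of the base point. A point with label $bt^j$ has fiber coordinate in $[j,j+1]$. By Claim 2 there is an $R$ such that close points have fiber coordinates at most $R$ apart.

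Take $\psi:D^4\to\tilde N\vee[0,\infty)$ from the Ray Lemma for this $R$, and consider
$$D^m\times D^4\to G_kK'',\qquad (z,w)\mapsto f(z,\psi(w)).$$
If $z\in\partial D^m$, then $(z,\psi(w))$ and $(-z,\psi(-w))$ are not close by the choice of $\phi$. If $w\in\partial D^4$, they are not close by the choice of $\psi$. So $G_k$ is $(m+4)$-spread.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $V=H_1(S;\Z)$ in Proposition \ref{model}. Then $M_V\setminus D$ is a smooth $(4g-6)$-manifold homotopy equivalent to $\T_g$. Its universal cover is contractible, so $\actdim\I_g\le4g-6$. The reverse inequality follows from Proposition \ref{lower} with $k=g-1$ and Lemma \ref{obstruct}.
\end{proof}

\section{Curves of compact type}\label{sec:ct}

We turn to Theorem \ref{ct}. For the upper bound we will cover $\T_g^c$ by closed strata. The first two lemmas estimate the two terms in the Covering Lemma.

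\begin{lemma}\label{factors}
We have $\cd\T^c_{0,n}\le2n-6$, $\cd\T^c_{1,n}\le2n-2$ and $\cd\T^c_{2,n}\le2n$. If $h\ge3$ and $\pi:\T^c_{h,n}\to\T^c_h$ forgets the marked points, then
$$\cd(\T^c_{h,n},\pi^{-1}D)\le2h-3+2n.$$
\end{lemma}

\begin{proof}
The first space is compact of complex dimension $n-3$. The second is a bundle over the upper half plane with compact fibers of complex dimension $n-1$.

For $h\ge2$ the map $\pi$ is proper and flat, with reduced fibers of complex dimension $n$, and it is locally trivial over each stratum. So for a local system $L$ the sheaves $F^q=R^q\pi_*L$ are locally constant on strata and vanish for $q>2n$. The statement for $h\ge3$ follows from the Leray spectral sequence, (\ref{shriek}) and Theorem \ref{rel}.

Let $h=2$. The components of $D$ are contractible, so Theorem \ref{rel} gives $H^i(\T_2^c;F^q)=0$ for $i\ge2$. It remains to show that $H^1(\T_2^c;F^{2n})=0$.

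The base is simply connected and $\pi$ has local sections everywhere. Hence the fundamental group of a smooth fiber maps onto $\pi_1(\T^c_{2,n})$. Let $L_0$ be the group of coinvariants of $L$. Evaluation on the fundamental cycles of the fibers maps $F^{2n}$ onto the constant sheaf $L_0$, and this map is an isomorphism over $\T_2$. Its kernel is a locally constant sheaf on $D$. Neither the kernel nor $L_0$ has first cohomology.
\end{proof}

Consider a tree whose vertices carry genera, and let $r_i$ be the number of vertices of genus $i$. Call a set of edges {\it light} if each connected component of it has total genus at most 2, or has at most one vertex of positive genus. The light sets form a simplicial complex. Grade its augmented cochain complex so that sets of $k$ edges lie in degree $k$.

\begin{lemma}\label{light}
With any coefficients, this cochain complex has no cohomology in degrees above $2r_0+\lfloor r_1/3\rfloor$.
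\end{lemma}

\begin{proof}
First consider, with the same grading, the complex of matchings in a forest with $m$ vertices. We recall why its cohomology vanishes above degree $m/3$. This is clear if there are no edges. Otherwise let $u$ be a leaf, $v$ its neighbor, and $w_i$ the other neighbors of $v$. The matchings that use no edge $vw_i$ form a cone with apex $uv$. The rest of the complex is the direct sum, shifted by one, of the matching complexes of the forests obtained by deleting $u,v,w_i$. Now use induction.

Filter the complex of light sets by the subset $A$ of edges that meet a vertex of genus 0. A component of $A$ with $j\ge1$ vertices of genus 0 has at most two other vertices, and so at most $j+1\le2j$ edges. Thus $|A|\le2r_0$.

For fixed $A$, consider the vertices of genus 1 that $A$ does not join to another vertex of positive genus. The remaining edges of a light set form an arbitrary matching in the forest spanned by these vertices. So each graded piece has no cohomology above degree $2r_0+\lfloor r_1/3\rfloor$.
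\end{proof}

The lower bound starts in genus 3. The next lemma can also be deduced from the Gysin sequence in \cite{Hain} and Gaifullin's recent theorem \cite{Gai} that $H_2(\I_3)$ is finitely generated. We give a direct argument.

\begin{lemma}\label{three}
$H^3(\T_3^c;\C)\ne0$.
\end{lemma}

\begin{proof}
Let $G=\I_3$. Let $\G=\{a_1,a_2,a_3\}$ cut $S$ into a six-holed sphere, and let $\Om=\Om(\G)$. We use the same letters for the homology classes of the curves. It suffices to find a class in $H^3(\T_3^c,D)=H^3[\cP]$ whose restriction to the subgroup $G_\G$ is nonzero.

Run the inductive step of Proposition \ref{types} for the empty type, with $x=a_1+a_2+a_3$. Then $\Om$ is minimal in $Q$. By the Covering Lemma, $H^3[\cP]\to H^3[\cP^=(\Om)]$ is onto. Also, $\G$ is minimal in $\cP^=(\Om)$. By excision, every class of the pair (\ref{piece}) therefore gives a class in $H^3[\cP^=(\Om)]$ with the same restriction to $G_\G$. So we only need a class of (\ref{piece}) with nonzero restriction.

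We use the notation of the Planar Lemma. The action on homology shows that $G_\G$ is the kernel of the homomorphism $\pi_1(\M_{0,6})\to\Z^3$ that sends the meridian of $D_I$ to $b_I\otimes b_I$, taken modulo the tensors $a_i\otimes a_i$. The corresponding cover $\tilde\M$ extends to an unramified cover $\tilde U$ of $U$, on which the functions (\ref{unit}) have logarithms. The cohomology of (\ref{piece}) is $H^*(\tilde U,\tilde U\setminus\tilde\M)$.

Number the holes so that $(b_1,\dots,b_6)=(a_1,a_2,a_3,-a_1,-a_2,-a_3)$. Normalize $z_1=0$, $z_5=1$, $z_6=\infty$, and let
$$P=\{0<z_2<z_3<z_4<1\},\qquad \eta=\frac{dz_2\wedge dz_3\wedge dz_4}{z_2(z_3-z_2)(z_4-z_3)(1-z_4)}.$$
The closure of $P$ in $\overline\M_{0,6}$ has nine facets, one on each divisor $D_I$ with $I$ cyclically consecutive. If $I$ consists of $k$ cyclic intervals, then $\eta$ has order $k-2$ along $D_I$. So $\eta$ has simple poles on these nine divisors and no other poles. Up to sign, their classes $b_I$ are
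$$a_1+a_2,\quad a_2+a_3,\quad a_3-a_1,\quad a_1+a_2+a_3,\quad a_2+a_3-a_1,\quad a_3-a_1-a_2.$$
None of them is allowed.

Take $q$ with $q(a_i,a_i)=0$, $q(a_1,a_2)=q(a_2,a_3)=1$ and $q(a_1,a_3)=-1$. Then $q(b_I,b_I)=2$ for each of the six classes. The form $\omega=u_q^{1/4}\eta$ is holomorphic and of top degree on $\tilde U$. It is closed and pulls back to zero on divisors, so it defines a class in $H^3(\tilde U,\tilde U\setminus\tilde\M)$.

At each facet of $P$ the form $\omega$ has order $-1/2$ and monodromy $-1$. Its argument is constant on $P$, so $\int_P\omega$ converges and is nonzero. The Pochhammer construction \cite[\S3.2]{AK} joins $2^9$ lifts of the truncated cell $P$ by tubes around the facets, and produces a compact cycle $z$ in the abelian cover $\tilde\M$. Shrinking the tubes gives $\int_z\omega=\pm2^9\int_P\omega\ne0$. So $\omega$ is nonzero in $H^3(\tilde\M)=H^3(G_\G)$.
\end{proof}

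\begin{proof}[Proof of Theorem \ref{ct}]
The space $\T_2^c$ is contractible, so let $g\ge3$. Put
$$n=\lfloor7g/3\rfloor-4=2g-4+\lfloor g/3\rfloor.$$
To a labelled stable tree $q$ assign the weight $\sum_v\max(h_v-2,0)$. Contracting a set of edges does not decrease the weight, and preserves it exactly when the set is light. So the union $X_w$ of the strata of weight $\le w$ is closed.

We apply the Covering Lemma to $(X_w,X_{w-1})$. We cover $X_w$ by closed strata, where $q\le q'$ means that $q$ is a contraction of $q'$. Trees of weight $<w$ contribute nothing.

Let $q$ have weight $w$, with $r$ vertices, of which $r_+$ have genus $\ge3$. Its closed stratum, relative to $X_{w-1}$, is the product of the spaces and pairs in Lemma \ref{factors}. The bound for a vertex is $2h_v+2n_v-4$, increased by 1 if $h_v\ge3$ and decreased by 2 if $h_v=0$. Since $\sum n_v=2r-2$, these bounds add up to
$$2g-4+r_+-2r_0.$$
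The cohomology of $(Q_{\le q},Q_{<q})$ is that of the complex in Lemma \ref{light}. So the sum of the two terms in the Covering Lemma is at most $2g-4+r_++\lfloor r_1/3\rfloor$. This is at most $n$, because $3r_++r_1\le g$. Hence $\cd\T_g^c\le n$. As $n\ge3$, Lemma \ref{wall} bounds the CW-dimension by $n$.

For the lower bound, let $d(g)$ be the top degree in which $H^*(\T_g^c;\C)$ is nonzero. Consider a divisor $i:D(V_1,V_2)\to\T^c_{h_1+h_2}$, and a nonzero class $\zeta$ on $\T^c_{h_1}\times\T^c_{h_2}$. The normal bundle of the divisor has Euler class $-\psi_1-\psi_2$, where $\psi_1,\psi_2$ are the Chern classes of the cotangent lines at the node. If $h_1,h_2\ge2$, the projection formula gives
$$p_*i^*i_*(\psi_1\,p^*\zeta)=-(2h_1-2)(2h_2-2)\,\zeta.$$
So $d(h_1+h_2)\ge d(h_1)+d(h_2)+4$. If $h_1\ge2$ and $h_2=1$, then $p_*i^*i_*(p^*\zeta)=-(2h_1-2)\zeta$, so $d(h_1+1)\ge d(h_1)+2$.

We have $d(2)=0$, and $d(3)\ge3$ by Lemma \ref{three}. It follows that $d(4)\ge5$ and that $d(g+3)\ge d(g)+7$ for all $g\ge2$. Therefore $d(g)\ge\lfloor7g/3\rfloor-4$.
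\end{proof}

\section{Questions}

We end with three questions that the arguments above leave open.

\noindent 1. The Johnson kernel is a subgroup of $\I_g$, so its action dimension is at most $4g-6$. Does equality hold? The groups $U_k$ with $k\ge2$ do not lie in it.

\noindent 2. Let $0<k<g$. Does the subgroup of $\Mod(S)$ that fixes pointwise a symplectic summand of $H_1(S;\Z)$ of rank $2k$ have action dimension $6g-6-2k$? This would interpolate between \cite{Des} and Theorem \ref{main}.

\noindent 3. Can the manifold in Theorem \ref{main} be realized as a complex submanifold of $\T_g$ of complex dimension $2g-3$?

\end{document}
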